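\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}

\title{Fast Decodable Codes Beyond and Near the Gilbert--Varshamov Bound\\ in the High-Noise Regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider explicit codes of nearly maximal distance over small alphabets, and ask how large their rate can be when decoding must be fast. We obtain the following results.
\begin{itemize}
\item \textbf{Fast Decodable Codes Beyond the GV Bound:} For all $\gamma,\eta>0$ and small $\eps$, we give codes of relative distance $1-\eps$ and rate $(1-\eta)\eps$ over an alphabet of size $O(1/\eps^2)$. They are encoded, and decoded from a $\frac{1-\eps}{2}$ fraction of errors, in deterministic time $O(n^{1+\gamma})$. A randomized decoder takes time $n\,\polylog\, n$. The rate is almost twice that of the Gilbert--Varshamov (GV) bound.
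\item \textbf{Fast Decodable Binary Codes Near the GV Bound:} We give $\eps$-balanced binary linear codes of rate $\eps^2/2^{O((\log\log(1/\eps))^3)}$. The best published constructions lose a factor $2^{\tilde O(\sqrt{\log(1/\eps)})}$. Our codes are decoded from a $\frac{1-\eps}{4}$ fraction of errors in deterministic time $n\,\polylog\, n$, for every $\eps$, constant or not.
\end{itemize}
Both decoders rely on a cheap auxiliary code attached to a code of large distance. The binary codes also use a new recursive method of bias amplification, which works for operators as well as for scalars.
\end{abstract}

\section{Introduction}

The rate of an error-correcting code measures how much information it carries, and its relative distance measures how much noise it survives. In the high-noise regime the relative distance is within $\eps$ of its largest possible value. The usual benchmark is the Gilbert--Varshamov (GV) bound, which is what a random linear code achieves. One would like explicit codes that meet or exceed this benchmark and can be decoded in close to linear time. We review what is known in two settings.

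\subsubsection*{Large Alphabets}
A code of relative distance $1-\eps$ has rate at most $\eps+o(1)$. Guruswami and Indyk \cite{GI02} reached rate $\Omega(\eps)$ with linear-time decoding, over an alphabet of size $2^{\poly(1/\eps)}$. Li and Mao \cite{LM24} reduced the alphabet size to $2^{\polylog(1/\eps)}$. They reached $\poly(1/\eps)$ only with a randomized construction, and left its derandomization open.

Algebraic geometry codes \cite{TVZ82,GS96} do better than random codes here. They have rate close to $\eps$ over an alphabet of size $O(1/\eps^2)$, where the GV bound gives about $\eps/2$. Their drawback is speed. Narayanan and Weidner \cite{NW19} found subcodes with subquadratic encoding, but their decoders are superquadratic. Couveignes and Gasnier \cite{CG23} obtained quasi-linear encoding and quasi-quadratic decoding, given suitable precomputed data.

\subsubsection*{Binary Codes}
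A binary linear code is \emph{$\eps$-balanced} if every nonzero codeword has relative weight in $[\frac{1-\eps}{2},\frac{1+\eps}{2}]$. The GV bound gives rate $\Omega(\eps^2)$, and the rate is at most $O(\eps^2\log(1/\eps))$ \cite{MRRW77}. If a code has rate $\eps^2/K$, we call $K$ its \emph{overhead}.

Ta-Shma \cite{TS17} achieved overhead $\eps^{-o(1)}$ by amplifying bias along walks on the wide replacement product of \cite{BT11}. Cohen and Cohen \cite{CC26} improved the overhead by reusing registers. Hsieh, Mohanty and Zhang \cite{HMZ26} gave a simpler construction with a larger overhead. Jeronimo, Mittal, Roy and Wigderson \cite{JMRW25} extended Ta-Shma's method to operators. Decoders for codes of this type appear in \cite{JQST20,JST21,BD22,RR23}. Their running times are polynomial only if $\eps$ is constant or tends to zero slowly.

\subsection{Our Results}

Our first theorem gives the parameters of algebraic geometry codes together with fast decoding.

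\begin{theorem}\label{thm:large}
For all $\gamma,\eta\in(0,1)$ and all sufficiently small $\eps>0$, there is an explicit family of $\F_2$-linear codes over an alphabet of size $O_{\gamma,\eta}(1/\eps^2)$, with relative distance at least $1-\eps$ and rate at least $(1-\eta)\eps$. A code of length $n$ in the family can be encoded, and decoded from fewer than $(1-\eps)n/2$ errors, in deterministic time $O_\eps(n^{1+\gamma})$. A randomized decoder recovers the message with probability at least $1-1/n$ in time $O_\eps(n\,\polylog\, n)$.
\end{theorem}

For an alphabet of size $q\ge1/\eps$, the GV rate at distance $1-\eps$ is at most $\eps\ln(\eps q)/\ln q$. For $q=O(1/\eps^2)$ this is at most $(\frac12+o(1))\eps$, so our codes lie above the GV bound when $\eta<\frac12$. We know of no earlier code above that bound with subquadratic decoding from errors up to half the distance. Table~\ref{tab:large} compares the results.

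\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|c|}
\hline
 & \textbf{Rate} & \textbf{Alphabet size} & \textbf{Explicit} & \textbf{Decoding time}\\ \hline
\cite{GI02} & $\Omega(\eps)$ & $2^{\poly(1/\eps)}$ & yes & $n$\\ \hline
\cite{LM24} & $\Omega(\eps)$ & $2^{\polylog(1/\eps)}$ & yes & $n$\\ \hline
\cite{LM24} & $\Omega(\eps)$ & $\poly(1/\eps)$ & no & $n$\\ \hline
\cite{NW19} & $(1-\eta)\eps$ & $O(1/\eps^2)$ & yes & more than $n^2$\\ \hline
Theorem~\ref{thm:large} & $(1-\eta)\eps$ & $O(1/\eps^2)$ & yes & $n^{1+\gamma}$, or $\tilde O(n)$ randomized\\ \hline
\end{tabular}
\caption{Codes decodable from a $(1-\eps)/2$ fraction of errors, for constant $\eps$.}
\label{tab:large}
\end{table}

Our second theorem concerns binary codes. See Table~\ref{tab:binary} for earlier bounds.

\begin{theorem}\label{thm:binary}
Fix $\eta\in(0,\frac14]$. For every $k$ and every $\eps\in(0,\frac14)$, there is an explicit $\eps$-balanced binary linear code of dimension $k$ and length
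\[
n\le O_\eta(k/\eps^2)\cdot 2^{O((\log\log(1/\eps))^3)} .
\]
It can be encoded, and list decoded from a $\frac12-\eta$ fraction of errors, in deterministic time $O_\eta(n\,\polylog\, n)$, with no further dependence on $\eps$. In particular, it can be uniquely decoded from fewer than $(1-\eps)n/4$ errors in that time.
\end{theorem}

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|}
\hline
 & \cite{TS17} & \cite{CC26} & Theorem~\ref{thm:binary}\\ \hline
\textbf{Overhead} & $2^{\tilde O(\log^{2/3}(1/\eps))}$ & $2^{\tilde O(\log^{1/2}(1/\eps))}$ & $2^{O((\log\log(1/\eps))^3)}$\\ \hline
\end{tabular}
\caption{Explicit $\eps$-balanced binary codes.}
\label{tab:binary}
\end{table}

The rate in Theorem~\ref{thm:binary} comes from the following amplification theorem.

\begin{theorem}\label{thm:amp}
Fix $\beta<1$. Let $S$ be a finite set, let $\eps\in(0,\frac14)$, and let $V=\mathbb{Z}_M^2$ with $M^2\ge4|S|/(1-\beta)$. In time $\poly(M,1/\eps)$ one can construct a set $Z$ with
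\[
|Z|\le\eps^{-2}\cdot2^{O_\beta((\log\log(1/\eps))^3)}
\]
and words $\omega(v,z)\in S^T$ for $(v,z)\in V\times Z$, where $T=O_\beta(\log(1/\eps))$, with the following property. For every map $f$ from $S$ to the unitary operators on a Hilbert space with $\|\E_s f(s)\|\le\beta$, and every $\varphi:V\to[-1,1]$,
\[
\Big\|\E_{v,z}\ \varphi(v)\,f(\omega_T(v,z))\cdots f(\omega_1(v,z))\Big\|\le\eps .
\]
\end{theorem}

Taking $f$ to be a group representation turns any Cayley expander of degree $|S|$ into one with second eigenvalue at most $\eps$ and degree $|S|\,\eps^{-2}\,2^{O((\log\log(1/\eps))^3)}$. This sharpens the main theorem of \cite{JMRW25}.

These results stop short of the ideal in three ways. The binary codes do not reach rate $\Omega(\eps^2)$. The decoders are not strictly linear time. The decoder in Theorem~\ref{thm:large} handles errors only, whereas that of \cite{LM24} also handles erasures.

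\subsection{Proof Overview}

\subsubsection*{Separating Distance from Decoding}
In the high-noise regime the rate tends to zero with $\eps$, but the unique decoding radius stays bounded away from the largest list decoding radius. A list decodable code with constant parameters can therefore carry the whole message at very little cost. We attach such a code to a code of large distance. The decoder reads only the attached part to obtain a few candidates, and then re-encodes them to find the right one. The code of large distance is never decoded.

Unique decoding by way of list decoding at low rates goes back to Guruswami and Indyk \cite{GI04}. Placing two codes side by side in each symbol is used in \cite{GI02,LM24}. For Theorem~\ref{thm:large}, the code of large distance is essentially that of \cite{NW19}. Our observation is that the attached code needs only $O(1)$ of the roughly $2\log(1/\eps)$ bits of a symbol, so the advantage over the GV bound survives.

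Binary symbols cannot be split. There we add the auxiliary codeword to the main one, and the function $\varphi$ in Theorem~\ref{thm:amp} absorbs its effect on the bias.

\subsubsection*{Amplification by Inserting Checksums}
Consider a walk that reads uniform symbols from $\F_q$. To match the GV bound, each symbol should shrink the bias by $\lambda=q^{-1/2}$. A plain expander walk shrinks it only by $\lambda^{1-a}$ for a constant $a>0$. We give a transformation that lowers $a$ by a constant factor, and apply it $O(\log\log(1/\eps))$ times.

The transformed walk keeps $B$ checksums of the products of consecutive symbols. Every $s$ steps it feeds one checksum to the old walk as an extra symbol, which costs no randomness. We decompose the state according to the characters of the checksum register. For the trivial character, the extra symbols act like uniform ones and give additional decay. For a nontrivial character, a step multiplies by a Hadamard matrix and has norm exactly $\lambda$, whatever the old walk does. This replaces the expander on the registers in \cite{TS17}, which loses a constant factor at every step.

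Two losses remain. First, each return to the trivial character restarts the analysis of the old walk. Returns are at least $B$ rounds apart, so this cost is spread thinly. Second, a nontrivial character may vanish on some steps. We choose the checksum coefficients so that this happens only $O(1)$ times per round on average.

\subsection*{Outline of the Paper}
Section~\ref{sec:pre} lists the tools we cite, and Section~\ref{sec:aux} builds the auxiliary code. Sections~\ref{sec:large}, \ref{sec:amp} and \ref{sec:binary} prove Theorems~\ref{thm:large}, \ref{thm:amp} and \ref{thm:binary}, respectively. Section~\ref{sec:open} lists open problems.

\section{Preliminary}\label{sec:pre}

Logarithms are in base $2$. Expectations over finite sets are uniform, and $L^2(X;\cH)$ denotes the functions $X\to\cH$ with $\|F\|^2=\E_x\|F(x)\|^2$. A code is \emph{explicit} if it can be constructed deterministically in time polynomial in its length. Encoders and decoders run on a RAM and may use tables produced by the construction.

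\begin{lemma}[\cite{Sud97,Ale05,Ber70}]\label{lem:rs}
Let $\F$ be a finite field of characteristic $2$ and $C$ a constant. Given $P\le Ck$ points of $\F^2$, only $O_C(1)$ polynomials of degree less than $k$ pass through more than $\sqrt{2kP}$ of them. They can be found deterministically in time $k\cdot\polylog(k|\F|)$.
\end{lemma}

\begin{lemma}[Gabber--Galil; see \cite{HLW06}, Section 8]\label{lem:gg}
For every $M$ there are eight explicit permutations of $\mathbb{Z}_M^2$ whose average has norm at most $0.9$ on the functions of mean zero.
\end{lemma}

\begin{lemma}[\cite{GS96,SAKSD01}]\label{lem:tower}
Let $p$ be a prime power and $Q=p^2$. Let $K_\ell=\F_Q(x_0,\dots,x_\ell)$, where $x_{i+1}^p+x_{i+1}=x_i^p/(x_i^{p-1}+1)$.
\begin{enumerate}
\item $[K_\ell:\F_Q(x_i)]=p^\ell$ for every $i$, and $K_\ell$ has genus less than $p^{\ell+1}$.
\item The function $x_0$ has a unique pole $P_\infty$, which has degree one.
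\item Every element of $\Omega=\{\alpha\in\F_Q:\alpha^p+\alpha\ne0\}$ splits completely in $K_\ell/\F_Q(x_0)$. The resulting $(p^2-p)p^\ell$ \emph{evaluation places} correspond to the solutions of the equations in $\Omega^{\ell+1}$.
\item For $u$ less than the number of evaluation places, the values of a basis of $\mathcal{L}(uP_\infty)$ at these places can be computed in polynomial time.
\end{enumerate}
\end{lemma}

\section{The Auxiliary Code}\label{sec:aux}

The following is a standard concatenated code. We give the proof to record its linearity and running time.

\begin{lemma}\label{lem:aux}
For every $\alpha\in(0,1]$ there are constants $b,c$ such that, for all large $N$ and all $k\le N/c$, there is an explicit $\F_2$-linear code $A:\F_2^k\to(\F_2^b)^N$ of relative distance at least $\frac12$ with the following properties. It can be encoded in time $N\,\polylog\,N$. Given a word $y$, the $O_\alpha(1)$ messages whose encodings agree with $y$ in at least $\alpha N$ positions can be found deterministically in time $N\,\polylog\,N$.
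\end{lemma}

\begin{proof}
Let $m=\lceil\log N\rceil$ and $b=\lceil24/\alpha^2\rceil$. Under a random linear map $\F_2^m\to(\F_2^b)^m$, a fixed nonzero message has at least $\alpha^2m/8$ zero symbols with probability at most $2^m2^{-3m}$. So there is an inner code in which distinct codewords agree in less than an $\alpha^2/8$ fraction of positions. The method of conditional expectations finds one in time $2^{O(m)}$. By the Johnson bound, at most $4/\alpha$ inner codewords have agreement at least $\alpha/2$ with any given word. We tabulate these lists for all $2^{bm}$ words.

The outer code is a Reed--Solomon code over $\F_{2^m}$ of length $N'=\lfloor N/m\rfloor$ and dimension $k'=\lfloor\alpha^3N'/256\rfloor$. For $c=512/\alpha^3$ and large $N$ it holds $k$ bits. Let $A$ be the concatenation, padded with zeros to length $N$. The claims on distance and encoding are immediate.

Suppose $A(x)$ agrees with $y$ in $\alpha N$ positions. For large $N$, at least $\alpha N'/4$ blocks then have agreement at least $\alpha/2$. The tables give $P\le4N'/\alpha$ points in total, and $\sqrt{2k'P}<\alpha N'/4$. Lemma~\ref{lem:rs} therefore finds $x$ among $O_\alpha(1)$ candidates, which we check by re-encoding.
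\end{proof}

\section{Fast Decodable Codes Beyond the GV Bound}\label{sec:large}

We first describe the code that supplies the distance. Splitting the tower into blocks to speed up encoding is due to Narayanan and Weidner \cite{NW19}. We prove the version that we need.

\begin{lemma}\label{lem:ag}
Let $p\ge4$ be a prime power, and let $d,K$ be positive integers with $K+3d(p-1)<p^2-p$. For every $e\ge1$ there is an explicit linear code over $\F_{p^2}$ of length $n=(p^2-p)p^{de}$ and rate $R_0=K/(p^2-p)$, in which every nonzero codeword has at most $(R_0+3d/p)n$ zeros. A message can be encoded in time $O_{p,d}(n^{1+1/d})$, and any single symbol of its encoding can be computed in time $O_{p,d}(n)$.
\end{lemma}

\begin{proof}
Put $\rho=p^e$, $\ell=de$ and $u=(2p+1)\rho$. Fix $\alpha_0\in\Omega$. Since $u\ge2g(K_e)-1+\rho$, the Riemann--Roch theorem shows that $\mathcal{L}(uP_\infty)\subseteq K_e$ maps onto $\F_Q^\rho$ under evaluation at the $\rho$ places above $x_0=\alpha_0$. Choose $\phi_1,\dots,\phi_\rho$ in this space with independent value vectors.

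These functions are independent over $\F_Q(x_0)$. Indeed, a relation could be scaled to have polynomial coefficients that do not all vanish at $\alpha_0$, and then evaluated above $\alpha_0$. Hence they form a basis of $K_e$ over $\F_Q(x_0)$.

For $1\le j\le d$, the subfield $\F_Q(x_{(j-1)e},\dots,x_{je})$ of $K_\ell$ is a copy of $K_e$ of index $p^{\ell-e}$. Let $\phi^{(j)}_i$ be the copy of $\phi_i$ in it. The $\phi^{(j)}_i$ span $K_{je}$ over $K_{(j-1)e}$. So the $p^\ell$ products $\phi^{(1)}_{i_1}\cdots\phi^{(d)}_{i_d}$ span $K_\ell$ over $\F_Q(x_0)$, and thus form a basis. The code evaluates
\[
g=\sum_{0\le t<K}\ \sum_{i_1,\dots,i_d}c_{t,i_1,\dots,i_d}\;x_0^t\,\phi^{(1)}_{i_1}\cdots\phi^{(d)}_{i_d}
\]
at the evaluation places, none of which is a pole. A nonzero message $c$ gives $g\ne0$. The pole divisor of $g$ has degree at most
\[
Kp^\ell+d\,u\,p^{\ell-e}=\big(K+d(2p+1)\big)p^\ell\le(R_0+3d/p)\,n ,
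\]
and this bounds the number of zeros.

To encode, first sum over $t$ for each value of $x_0$. Then, for $j=1,\dots,d$, sum over $i_j$ for each choice of $x_{(j-1)e+1},\dots,x_{je}$. Every intermediate table has $n$ entries, and each entry costs at most $\max(K,\rho)$ multiplications, where $\rho\le n^{1/d}$. For a single place the tables shrink geometrically, so the cost is $O_{p,d}(n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Let $d=\lceil1/\gamma\rceil$, let $p$ be the least power of $2$ with $p\ge12d/(\eta\eps)$, and let $K=\lfloor(1-\eta/2)\eps(p^2-p)\rfloor$. Let $\mathcal{C}_0$ be the code of Lemma~\ref{lem:ag}. Its rate satisfies $(1-3\eta/4)\eps\le R_0\le\eps$, and distinct codewords agree in at most $(1-\eta/4)\eps n$ positions.

A message has $k\le\eps n\log Q$ bits. Take $b,c$ from Lemma~\ref{lem:aux} with $\alpha=\frac12$. Since $\log Q=O_{\gamma,\eta}(\log(1/\eps))$, we have $k\le n/c$ for small $\eps$. So for large $n$ there is an auxiliary code $A$ of length $n$ for the same messages. Define
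\[
\mathcal{C}(x)_i=\big(\mathcal{C}_0(x)_i,\ A(x)_i\big)\in\F_Q\times\F_2^b .
\]
The alphabet has size $2^bQ=O_{\gamma,\eta}(1/\eps^2)$, and the distance is at least that of $\mathcal{C}_0$. The rate is $R_0\log Q/(\log Q+b)$, which is at least $(1-\eta)\eps$ once $\log Q\ge4b/\eta$.

Let $y$ differ from $\mathcal{C}(x)$ in fewer than $(1-\eps)n/2$ positions. List decoding the second components gives $O(1)$ candidates, among them $x$. In the first components, $y$ has relative agreement more than $\frac{1+\eps}{2}$ with $\mathcal{C}_0(x)$. With any other codeword of $\mathcal{C}_0$ its relative agreement is at most
\[
\frac{1-\eps}{2}+\Big(1-\frac\eta4\Big)\eps=\frac{1+\eps}{2}-\frac{\eta\eps}{4}.
\]
The deterministic decoder encodes every candidate and returns the one of largest agreement. The randomized decoder estimates the agreements from $O(\log n/(\eta\eps)^2)$ random positions, each of which costs $O_\eps(n)$. By Hoeffding's inequality it errs with probability at most $1/n$.
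\end{proof}

\section{Bias Amplification}\label{sec:amp}

In this section $\F=\F_q$, where $q$ is a power of $64$. We write $\lambda=q^{-1/2}$ and $\psi(y)=(-1)^{\mathrm{Tr}(y)}$.

\begin{definition}
A \emph{program} on a Hilbert space $\cH$ is a sequence $U_1,U_2,\dots$ of maps from $\F$ to the unitary operators on $\cH$. Put $M_t=\E_uU_t(u)$. For an interval $I=\{i+1,\dots,j\}$, put $M_I=M_j\cdots M_{i+1}$. The program has \emph{waste $(\kappa,a)$} if
\[
\|M_I\|\le\lambda^{(1-a)|I|-\kappa}\qquad\text{for every interval }I .
\]
\end{definition}

\subsection*{The Checksum Coefficients}

Time is divided into \emph{rounds} of $s$ steps. Step $i$ of round $j$ has a coefficient vector $c_{j,i}\in\F^B$, which depends only on $i$ and $j\bmod B$. A \emph{path} is a sequence $x=(x_j)$ in $\F$. Its \emph{window} in round $j$ is $\theta^{(j)}=(x_j,\dots,x_{j+B-1})$. Step $(j,i)$ is \emph{lost} for $x$ if $\theta^{(j)}\ne0$ and $\langle\theta^{(j)},c_{j,i}\rangle=0$. The next lemma is an approximate form of the distance property of strongly MDS convolutional codes \cite{GRS06}.

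\begin{lemma}\label{lem:coef}
Let $s\ge2$ and $q\ge(Bs)^3$. In time $q^{O(B)}$ one can choose the $c_{j,i}$ so that the following holds for every path and every sequence of consecutive rounds. If $w$ of the variables $x_j$ occurring in these rounds are nonzero, then at most $6w$ steps in these rounds are lost.
\end{lemma}

\begin{proof}
Choose the $Bs$ vectors independently and uniformly. Fix $B$ consecutive rounds, and an assignment of weight $w\ge1$ to their $2B-1$ variables. The steps are lost independently, each with probability at most $1/q$. So at least $3w$ steps are lost with probability at most $(Bs/q)^{3w}$. There are $B$ starting rounds modulo $B$, and at most $(2Bq)^w$ assignments of weight $w$. The expected number of violations is therefore at most
\[
B\sum_{w\ge1}\Big(\frac{2B(Bs)^3}{q^2}\Big)^w\le\frac{4}{Bs^3}<1 .
\]
The method of conditional expectations finds a choice with no violation in time $q^{O(B)}$. The bound $3w$ then also holds for fewer than $B$ rounds, since the unused variables may be set to zero.

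Finally, split any sequence of consecutive rounds into groups of $B$ rounds, the last possibly shorter. Each variable occurs in at most two groups, which gives the bound $6w$.
\end{proof}

\subsection*{The Transformation}

Given a program $U$ on $\cH$, we define a program $U'$ on $\cH'=L^2(\F\times\F^B;\cH)$. It has registers $h\in\F$ and $w\in\F^B$. To \emph{feed} a symbol $y$ means to apply $U_\tau(y)$ to the $\cH$-component, where $\tau$ is the first index not yet used. On input $u$, step $i$ of round $j$ does the following.
\begin{enumerate}
\item Replace $(h,w)$ by $(h',w')=(h+u,\ w+h(h+u)c_{j,i})$.
\item Feed $h'$.
\item If $i=s$, feed $w'_1$, and then rotate $w'$ to $(w'_2,\dots,w'_B,w'_1)$.
\end{enumerate}
Each operation either permutes the register values or applies a unitary controlled by them. So $U'$ is a program.

\begin{theorem}\label{thm:step}
Let $U$ have waste $(\kappa,a)$, where $0<a\le1-\delta$ for some $\delta>0$, and $6B\le\kappa\le14B-2$. Let $s=\lceil22/a\rceil$, and suppose that $q\ge(Bs)^3$ and $\lambda^{\delta/2}\le\frac12$. With the coefficients of Lemma~\ref{lem:coef}, the program $U'$ has waste $(\kappa+16,a')$, where $a'=a-\delta/(2s)$.
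\end{theorem}

\begin{proof}
Note that $a's\ge21$. For $\theta\in\F^B$, let $\cH'_\theta$ consist of the functions $\psi(\langle\theta,w\rangle)F(h)$. These subspaces form an orthogonal decomposition of $\cH'$. Let $P^0$ be the projection onto $\cH'_0$.

Operations 1 and 2, averaged over $u$, preserve each $\cH'_\theta$. They act on it by
\begin{equation}\label{eq:step}
F\ \longmapsto\ \Big(h'\mapsto U_\tau(h')\,\E_h\,\psi\big(\langle\theta,c_{j,i}\rangle hh'\big)F(h)\Big).
\end{equation}
By Parseval's identity, this map has norm $\lambda$ if $\langle\theta,c_{j,i}\rangle\ne0$. It always has norm at most $1$.

Operation 3 is a unitary operator. We write $E$ for it, suppressing the round. For every $y\in\F^{B-1}$, it maps $\bigoplus_{x}\cH'_{(x,y)}$ into $\bigoplus_{x'}\cH'_{(y,x')}$. Moreover, $P^0EP^0$ acts by $F(h)\mapsto M_\tau F(h)$.

Fix an interval $I$, and cut it at the ends of rounds into nonempty \emph{pieces} $I_1,\dots,I_m$. All pieces except possibly the first and the last are full rounds. Let $T_j$ be the product of the maps \eqref{eq:step} over $I_j$. Up to a unitary factor on the left,
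\[
M'_I=T_mET_{m-1}\cdots ET_1 .
\]
Write $T_j=T_j^0+T_j^1$ with $T_j^0=T_jP^0$, and expand the product into $2^m$ terms. It suffices to show that each term has norm at most
\begin{equation}\label{eq:goal}
2^{-m}\,\lambda^{(1-a')|I|-\kappa-16}.
\end{equation}
Fix a term. Call a maximal sequence of consecutive factors $T^0_j$ a \emph{trivial run}, and one of factors $T^1_j$ a \emph{twisted run}. The operator of a run includes the factors $E$ inside it. The operator of a twisted run also includes $EP^0$ on its right if a trivial run precedes it, and $P^0E$ on its left if one follows it. The term is the product of the operators of its runs.

\begin{claim}\label{cl:trivial}
A trivial run with $g$ pieces and $\ell$ steps has norm at most $2^{-g}\lambda^{(1-a')\ell-\kappa-2}$.
\end{claim}

\begin{proof}
For $\theta=0$, the map \eqref{eq:step} sends $F$ to $h'\mapsto U_\tau(h')\E_hF(h)$. So the symbol fed by one step is averaged by the next step, and each checksum fed inside the run is averaged by $P^0$. The run feeds $\ell+g-1$ symbols, and all but the last are averaged. It thus sends $F$ to $h'\mapsto U_{\tau'}(h')M_J\E_hF(h)$, for an interval $J$ of length $\ell+g-2$. Since $\ell\le gs$ and $1-a\ge\delta$,
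\[
(1-a)(\ell+g-2)-\kappa\ \ge\ (1-a')\ell-\frac{\delta\ell}{2s}+\delta g-2-\kappa\ \ge\ (1-a')\ell+\frac{\delta g}{2}-\kappa-2 .
\]
The claim follows from the waste of $U$ and $\lambda^{\delta/2}\le\frac12$.
\end{proof}

Call a path \emph{admissible} for a twisted run if its window is nonzero in every round of the run, and zero in each adjacent round that belongs to a trivial run.

\begin{claim}\label{cl:path}
A twisted run with $\ell$ steps has norm at most $\lambda^{\ell-k}$, where $k$ is the largest number of its steps that are lost for an admissible path. If no path is admissible, its operator is zero.
\end{claim}

\begin{proof}
The operator has the form $D_rE\cdots ED_1$, where each $D_i$ is some $T^1_j$ or $P^0$, and preserves every $\cH'_\theta$. Let $\nu_i(\theta)$ be the norm of $D_i$ on $\cH'_\theta$. Define
\[
\Phi_r=\nu_r,\qquad \Phi_i(x,y)=\nu_i(x,y)\max_{x'}\Phi_{i+1}(y,x').
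\]
We show by downward induction on $i$ that
\[
\|D_rE\cdots ED_i\,\xi\|^2\le\sum_\theta\Phi_i(\theta)^2\|\xi_\theta\|^2 ,
\]
where $\xi_\theta$ is the component of $\xi$ in $\cH'_\theta$. The case $i=r$ is clear. For $i<r$, put $\zeta=ED_i\xi$. For each $y$ we have
\[
\sum_{x'}\|\zeta_{(y,x')}\|^2=\sum_x\|(D_i\xi)_{(x,y)}\|^2\le\sum_x\nu_i(x,y)^2\|\xi_{(x,y)}\|^2 .
\]
Apply the induction hypothesis to $\zeta$, and bound $\Phi_{i+1}(y,x')$ by its maximum over $x'$. This gives the bound for $i$.

So the norm is at most $\max_\theta\Phi_1(\theta)$, which is the largest product of the $\nu_i$ along the windows of a path. This product is zero unless the path is admissible. For an admissible path, every step that is not lost contributes a factor $\lambda$, by \eqref{eq:step}.
\end{proof}

Now consider a twisted run with $c$ pieces and $\ell$ steps. Its rounds involve $c+B-1$ variables. If it is adjacent to a trivial run, then $B-1$ of them vanish on every admissible path, so $k\le6c$ by Lemma~\ref{lem:coef}. In general $k\le6(c+B-1)$. Each full round contributes at least $21$ to $a'\ell$. There are three cases.
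\begin{itemize}
\item \emph{The run lies between two trivial runs.} If $c<B$, the two zero windows cover all its variables, and no path is admissible. Otherwise all its pieces are full, and $a'\ell-k\ge15c\ge c+14B$.
\item \emph{The run is adjacent to exactly one trivial run.} At least $c-1$ pieces are full, so $a'\ell-k\ge15c-21\ge c-7$.
\item \emph{The run is all of $I$.} Then $a'\ell-k\ge21\max(c-2,0)-6(c+B-1)\ge c-6B-8$.
\end{itemize}
As $\lambda\le\frac12$, Claim~\ref{cl:path} bounds the norm of the run by $2^{-c}\lambda^{(1-a')\ell}$ times $\lambda^{14B}$, $\lambda^{-7}$ or $\lambda^{-6B-8}$, respectively.

If the term has no trivial run, then \eqref{eq:goal} follows from $6B+8\le\kappa+16$. If it has $e\ge1$ trivial runs, then it has $e-1$ twisted runs of the first kind and at most two of the second. Multiplying these bounds with those of Claim~\ref{cl:trivial} gives $2^{-m}\lambda^{(1-a')|I|-\kappa'}$, where
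\[
\kappa'\le e(\kappa+2)-14B(e-1)+14\le\kappa+16 .
\]
This proves \eqref{eq:goal}.
\end{proof}

\subsection*{Iterating the Transformation}

\begin{proof}[Proof of Theorem~\ref{thm:amp}]
We start from the usual expander walk (see \cite{TS17,JMRW25}). Let $f$ act on $\cH_0$. Map $V$ to $S$ as evenly as possible, and regard $f$ as a function on $V$. Then $\|\E_vf(v)\|\le\beta+|S|/|V|\le\frac{1+\beta}{2}$.

On $L^2(V;\cH_0)$, let $\Pi$ multiply the value at $v$ by $f(v)$. Let $P_1,\dots,P_8$ be the permutations of Lemma~\ref{lem:gg}, let $G$ be their average, and let $J$ be the projection onto constant functions. We can write $G=0.1J+0.9C$ with $\|C\|\le1$. Since $\|J\Pi J\|\le\frac{1+\beta}{2}$,
\[
\|G\Pi G\|\le\nu:=1-\frac{1-\beta}{200}.
\]
For $q=64^m$, identify $u\in\F$ with $(i_1,j_1,\dots,i_m,j_m)\in[8]^{2m}$, and put
\[
U_t(u)=(P_{j_m}\Pi P_{i_m})\cdots(P_{j_1}\Pi P_{i_1}).
\]
Then $\|M_t\|\le\nu^m=\lambda^\delta$, where $\delta=\log_8(1/\nu)$. So this program has waste $(0,1-\delta)$.

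Set
\[
N=\lceil\log(1/\eps)\rceil,\qquad L=\lceil(46/\delta)\ln N\rceil,\qquad B=2L ,
\]
and let $q$ be the least power of $64$ with $q\ge(23BN)^3$ and $\lambda^{\delta/2}\le\frac12$. Each of $L$, $B$ and $\log q$ is $O_\beta(\log N)$.

Starting from $(\kappa,a)=(6B,1-\delta)$, apply Theorem~\ref{thm:step} as long as $a>1/N$. Each application has $s\le23/a\le23N$, so it multiplies $a$ by at most $1-\delta/46$. Hence there are at most $L$ applications. Before each one, $6B\le\kappa\le6B+16(L-1)\le14B-2$, so the hypotheses hold. The final program has waste $(\kappa,a)$ with $\kappa\le14B$ and $a\le1/N$.

Let $t_0=\log_{1/\lambda}(1/\eps)\le N$ and $t=\lceil(t_0+\kappa)/(1-a)\rceil\le t_0+2\kappa+3$. Then $\|M_{\{1,\dots,t\}}\|\le\eps$. Let $Z$ be the set of all choices of the initial register values and of the inputs $u_1,\dots,u_t$. Then
\[
|Z|\le q^{(B+1)L+t}\le\eps^{-2}q^{(B+1)L+2\kappa+3}=\eps^{-2}\,2^{O_\beta(\log^3N)} .
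\]

For fixed inputs, the program permutes the values of $v$ and the registers. Along the way it multiplies the $\cH_0$-component by a sequence of operators $f(s)$. This sequence defines the word $\omega(v,z)$, which does not depend on $f$. For unit vectors $\xi,\xi'\in\cH_0$,
\[
\big\langle\mathbf 1\otimes\xi',\ M_{\{1,\dots,t\}}(\varphi\otimes\xi)\big\rangle=\E_{v,z}\ \varphi(v)\,\big\langle\xi',\ f(\omega_T)\cdots f(\omega_1)\xi\big\rangle ,
\]
where $\varphi$ is viewed as constant in the registers. The left side is at most $\eps$ in absolute value, as required.

Each application lengthens the symbol stream by a factor at most $1+1/s\le1+a/22$, and $a$ decreases geometrically. So $T=O_\beta(mt)=O_\beta(\log(1/\eps))$. The coefficients are found in time $q^{O(B)}=2^{O_\beta(\log^2N)}$, which is at most $\poly(1/\eps)$.
\end{proof}

\section{Fast Decodable Binary Codes Near the GV Bound}\label{sec:binary}

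\begin{proof}[Proof of Theorem~\ref{thm:binary}]
Apply Lemma~\ref{lem:aux} with $\alpha=\eta^3/8$ to get a code $A_0$ of dimension $k$ and length $O_\eta(k)$. Let $S$ be the multiset of linear forms $x\mapsto\langle A_0(x)_i,j\rangle$, over all positions $i$ and all $j\in\F_2^b$. For $x\ne0$, the average $\E_{s\in S}(-1)^{s(x)}$ is the fraction of zero symbols of $A_0(x)$, which is at most $\frac12$.

Apply Theorem~\ref{thm:amp} with $\beta=\frac12$ and $|V|=O_\eta(k)$. Let $A$ be a second code from Lemma~\ref{lem:aux}, with the same $\alpha$ and with positions indexed by $V$. Define
\[
\mathcal{C}(x)_{v,z,j}=\sum_{t=1}^T\omega_t(v,z)(x)+\langle A(x)_v,j\rangle,\qquad (v,z,j)\in V\times Z\times\F_2^b .
\]
This code is linear, and its length $n=2^b|V||Z|$ is as claimed. It is encoded in time $n\,\polylog\,n$, because $T=O(\log(1/\eps))=O(\log n)$.

For $x\ne0$, put $f(s)=(-1)^{s(x)}$ and $\varphi(v)=\E_j(-1)^{\langle A(x)_v,j\rangle}$. The bias of $\mathcal{C}(x)$ is $|\E_{v,z}\varphi(v)\prod_tf(\omega_t(v,z))|$, which is at most $\eps$ by Theorem~\ref{thm:amp}. So $\mathcal{C}$ is $\eps$-balanced.

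Given a received word $y$, let $\hat y_{v,z}(\sigma)=\E_j(-1)^{y_{v,z,j}+\langle\sigma,j\rangle}$ for $\sigma\in\F_2^b$. The decoder proceeds as follows.
\begin{enumerate}
\item For each $(v,z)$, list the symbols $\sigma$ with $|\hat y_{v,z}(\sigma)|\ge\eta/2$. By Parseval's identity there are at most $4/\eta^2$ of them.
\item For each $z$ and each $i\le4/\eta^2$, form a word indexed by $V$ from the $i$-th entries of these lists, filling in missing entries arbitrarily. List decode it in $A$.
\item Keep the messages that were found for at least an $\eta$ fraction of the values $z$. Encode them, and output those within distance $(\frac12-\eta)n$ of $y$.
\end{enumerate}

Suppose $\mathcal{C}(x)$ is within distance $(\frac12-\eta)n$ of $y$. The first summand of $\mathcal{C}(x)_{v,z,j}$ does not depend on $j$, so
\[
\E_{v,z}\,|\hat y_{v,z}(A(x)_v)|\ge2\eta .
\]
Hence at least an $\eta$ fraction of the $z$ satisfy $\E_v|\hat y_{v,z}(A(x)_v)|\ge\eta$. For each such $z$, the symbol $A(x)_v$ is listed for at least an $\eta/2$ fraction of the $v$. One of the words in step 2 then has relative agreement at least $\eta^3/8$ with $A(x)$. So $x$ is found for this $z$, and it survives step 3.

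Each $z$ takes time $O_\eta(|V|\,\polylog\,|V|)$ and yields $O_\eta(1)$ messages. After sorting, only $O_\eta(1)$ messages are kept for encoding. The total time is $O_\eta(n\,\polylog\,n)$. For unique decoding, note that $(1-\eps)/4<\frac12-\eta$, and return the closest codeword in the list.
\end{proof}

\section{Open Problems and Future Directions}\label{sec:open}

\subsection{Reducing the Overhead}
The exponent $3$ in Theorem~\ref{thm:amp} counts three factors of $\log\log(1/\eps)$: the number of transformations, the number of checksums in each, and the size of a symbol. We do not know whether the overhead can be made polylogarithmic in $1/\eps$. Explicit binary codes of rate $\Omega(\eps^2)$ remain the main goal.

\subsection{Faster Decoding and Other Rates}
Theorem~\ref{thm:large} needs low rate, since the auxiliary code must hold the whole message in $O(1)$ bits per position. Can codes beyond the GV bound be decoded from errors in near-linear time at every rate? Can the time be made linear?

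\subsection{List Decoding}
Our binary codes are list decoded only to radius $\frac12-\eta$ for constant $\eta$. Explicit binary codes of rate $\eps^{2+o(1)}$ that are list decodable from a $\frac12-\eps$ fraction of errors, with lists of polynomial size, appear to need new ideas.

\end{document}
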